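\documentclass[letterpaper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}
\def\id{\operatorname{id}}
\def\Ch{\widehat{\mathbb{C}}}
\def\F{\mathcal{F}_a}
\def\Lreg{\Lambda_{\mathrm{reg}}}
\def\eps{\varepsilon}

\begin{document}

\title[Invariant sets of free correspondences]{Invariant compact sets of free holomorphic correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the completely invariant compact sets of positive capacity of a holomorphic correspondence whose generic orbits are trees and which preserves no probability measure. If there is such a set other than the whole surface, then the correspondence is real, or it satisfies a converse of the Klein combination theorem. In the second case the complement of the limit set splits into parts on which the dynamics is discontinuous, is that of a single holomorphic map, or is that of a dihedral group. This gives the structure of the non-polar compact solutions of $A^{-1}(K)=B^{-1}(K)$ for very general rational functions of different degrees. We also obtain a dichotomy for the Bullett--Penrose family at all non-real parameters outside a countable set.
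\end{abstract}
\maketitle

\section{Introduction}

In 2002, Dinh \cite{Din02} determined the pairs of polynomials $A,B$ such that
\begin{equation}\label{one}
A^{-1}(K)=B^{-1}(K)
\end{equation}
for a compact set $K\subset\mathbb{C}$ of positive capacity, and in \cite{Din05} he treated all infinite compact sets. In 2008, Pakovich \cite{Pak08} solved the more general equation
\begin{equation}\label{two}
A^{-1}(K_1)=B^{-1}(K_2)
\end{equation}
by reducing it to a functional equation $C\circ A=D\circ B$. These methods are specific to polynomials, and Pakovich observes in \cite{Pak25a} that the problem for rational functions is largely unresolved. See \cite{Bel} for finite sets, and \cite{Pak25b} for sets contained in a finitely generated field.

Rational functions give solutions that need not come from a functional equation. Any two Blaschke products share the preimage of the unit circle. Fractal solutions arise as limit sets of Klein combinations of correspondences \cite{Bul00,BulPen01}, among them the matings of quadratic maps with the modular group \cite{BulPen94,BulLom20}. We will show that, in the absence of relations and of invariant measures, every solution is explained by a real structure or by a fractional form of Klein combination.

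Let $X$ and $\Gamma$ be compact Riemann surfaces, possibly disconnected, and let $\pi_1,\pi_2:\Gamma\to X$ be holomorphic and nonconstant on each component. We regard the correspondence $F=\pi_2\circ\pi_1^{-1}$ as a graph with vertex set $X$, in which each $\zeta\in\Gamma$ is an edge joining $\pi_1(\zeta)$ and $\pi_2(\zeta)$. The connected components of this graph are the \emph{orbits}. A set $K$ is \emph{invariant} if it is a union of orbits, that is, if $\pi_1^{-1}(K)=\pi_2^{-1}(K)$. The \emph{valence} $\kappa(x)$ is the total number of preimages of $x$ under $\pi_1$ and $\pi_2$. Preimages are always counted with multiplicity. We assume throughout that $\kappa\geq 2$ and that no proper nonempty union of components of $X$ is invariant. Both conditions are automatic when $X$ is connected. With $\pi_1=A$ and $\pi_2=B$, equation (\ref{one}) is the case $X=\Ch$, and (\ref{two}) is the case $X=\Ch\sqcup\Ch$.

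\begin{definition} The correspondence $F$ is \emph{free} if all but countably many of its orbits are trees. It is \emph{non-elementary} if no probability measure $\nu$ on $X$ satisfies $\pi_1^*\nu=\pi_2^*\nu$.
\end{definition}

Rational maps of degree at least $2$ have both properties, and so do non-elementary free groups of M\"obius maps. A non-elementary correspondence has a smallest non-polar closed invariant set $\Lambda$, its \emph{limit set} (see Proposition \ref{limit}). Put $\Omega\coloneqq X\setminus\Lambda$. We call a \emph{block} the union of the orbits that meet a given component of $\Omega$. The blocks are open and partition $\Omega$, so the non-polar closed invariant sets are obtained by adding to $\Lambda$ a relatively closed invariant subset of each block. We say that a block $W$ is
\begin{itemize}
\item of \emph{Kleinian type} if each compact subset of $W$ meets every orbit in a bounded number of points;
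\item of \emph{Fatou type} if there is a proper holomorphic map $f:W\to W$ whose grand orbits are the orbits of $F$ in $W$;
\item of \emph{dihedral type} if some nonempty union of components of $W$ has a branched double cover on which the preimages of the orbits of $F$ are the orbits of a group generated by two holomorphic involutions.
\end{itemize}
Our main result is the following.

\begin{theorem}\label{A} If $F$ is free and non-elementary, then at least one of the following holds.
\begin{itemize}
\item[1.] $\Lambda=X$, and every point outside a polar set has a dense orbit.
\item[2.] $F$ is \emph{real}: there are anti-holomorphic involutions $\sigma$ of $X$ and $\tilde\sigma$ of $\Gamma$ such that $\pi_i\circ\tilde\sigma=\sigma\circ\pi_i$ for $i=1,2$, and $\sigma$ fixes every point of $\Lambda$.
\item[3.] $\Lambda$ is nowhere dense, and every block is of Kleinian, Fatou or dihedral type.
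\end{itemize}
\end{theorem}

No assumption is made on critical orbits, and no discreteness or expansion is assumed.

In a Klein combination one has a partition $\Gamma=\Delta_1\sqcup\Delta_2$ such that $\pi_1|_{\Delta_1}$ and $\pi_2|_{\Delta_2}$ are injective with disjoint images. Equivalently, the indicator function of $\Delta_1$ satisfies (\ref{klein}) below. Theorem \ref{A} rests on the following converse. We write $|\nu|$ for the mass of a measure, and $\wedge$ for the minimum of two measures.

\begin{theorem}\label{B} Let $F$ be free, non-elementary and not real, and suppose $\Lambda\neq X$. Then
\begin{itemize}
\item[1.] there is a harmonic function $u:\pi_1^{-1}(\Omega)\to[0,1]$ such that
\begin{equation}\label{klein}
\sum_{\pi_1(\zeta)=x}u(\zeta)+\sum_{\pi_2(\zeta)=x}(1-u(\zeta))\leq 1\quad\mbox{for all }x\in\Omega;
\end{equation}
\item[2.] every finite non-atomic measure $\nu$ on $X$ satisfies
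\begin{equation}\label{ineq}
|\pi_1^*\nu\wedge\pi_2^*\nu|\leq|\nu|.
\end{equation}
\end{itemize}
\end{theorem}

Part 2 gives a test for density of orbits that involves no iteration. In the next statement, \emph{very general} means outside a countable union of proper algebraic subsets.

\begin{theorem}\label{C} Let $(A,B)$ be a very general pair of rational functions of degrees $k\neq l$, and suppose (\ref{one}) holds for a non-polar compact set $K\neq\Ch$. Then there are M\"obius maps $M,N$ such that $M\circ A\circ N$ and $M\circ B\circ N$ have real coefficients, or else part 3 of Theorem \ref{A} and both parts of Theorem \ref{B} hold.
\end{theorem}

Finally, put $Q(z)\coloneqq z^3-3z$ and $R_a(z)\coloneqq\left(\frac{z-1}{z-a}\right)^2$ for $a\neq 1$, and let $J_a$ be the deck involution of $R_a$. The Bullett--Penrose correspondence $\F$ sends $z$ to the points $J_a(w)$ with $\frac{Q(z)-Q(w)}{z-w}=0$. Its grand orbits are the edge sets of the orbits of the pair $(Q,R_a)$, with $X=\Ch\sqcup\Ch$.

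\begin{theorem}\label{D} For every $a\in\mathbb{C}\setminus\mathbb{R}$ outside a countable set, the pair $(Q,R_a)$ satisfies part 1 or part 3 of Theorem \ref{A}. If moreover $|a|$ is large, then every point outside a polar set has a dense grand orbit under $\F$.
\end{theorem}

\subsection{Notes and references}

Our results do not cover correspondences with relations, those with an invariant probability measure, or polar invariant sets. For the family $\F$ on and near its Klein combination locus, see \cite{BulCur12,BulLom20,Tess}.

The spectral gap in Lemma \ref{gap} and the construction of the measure $\mu$ follow Dinh, Kaufmann and Wu \cite{DKW}. A version of the gap for length elements is \cite[Lemma 3.3]{KLZ}, where it is used to construct periodic points when no critical value is periodic. We include proofs because our surfaces may be disconnected and our critical values may be periodic.

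The commutator estimate in Section \ref{near} is the Zassenhaus argument in the form given by Ghys \cite{Ghy93}. The passage from maps near the identity to flows goes back to Levin \cite{Lev90}, Nakai \cite{Nak94}, and Loray and Rebelo \cite{LorReb03}. For a rational map, Proposition \ref{reflection} is a theorem of Fatou; see \cite{EreStr11}.

Inequality (\ref{ineq}) is an analogue of having cost at most one \cite{Gab00}, and its relation with non-discreteness is modelled on the theorem of Carri\`ere and Ghys \cite{CarGhy85}. We count non-backtracking paths as in \cite{AHL}. Comparing entropy with a Lyapunov exponent under a discreteness hypothesis is an idea used, for instance, in \cite{Der13}. Extending a decomposition of the limit set harmonically is in the spirit of Culler and Shalen \cite{CulSha92}.

\subsection{Organization}

Section \ref{prelim} fixes notation and introduces a random walk along the orbits. In Section \ref{limitset} we construct $\Lambda$ and find attracting fixed points in it. In Section \ref{near} we show that a measure violating (\ref{ineq}) produces branches converging to the identity. In Section \ref{real} we prove that if such branches exist near a point of $\Lambda\neq X$, then $F$ is real. We apply this to harmonic measure in Section \ref{classification} to prove Theorems \ref{B} and \ref{A}. Theorems \ref{C} and \ref{D} are proven in Section \ref{families}.

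\section{Preliminaries}\label{prelim}

\subsection{Edges and Branches}

Let $E\coloneqq\Gamma\times\lbrace +,-\rbrace$ be the surface of oriented edges, and let $e\mapsto\bar e$ be the reversal. The origin map $o:E\to X$ is $\pi_1$ on $\Gamma\times\lbrace+\rbrace$ and $\pi_2$ on $\Gamma\times\lbrace-\rbrace$, and the terminus is $t(e)\coloneqq o(\bar e)$. For a function $\psi$ on $E$, put $o_*\psi(x)\coloneqq\sum_{o(e)=x}\psi(e)$. This operator preserves continuity, and the pull-back of measures is its adjoint.

The maps $o$ and $t$ are open and proper. Hence closures and interiors of invariant sets are invariant, and every orbit meets every component of $X$. A non-polar invariant set is non-polar in every component.

If $e$ is critical for neither $o$ nor $t$, it defines a conformal germ $g_e\coloneqq t\circ o^{-1}$ at $o(e)$. A \emph{branch} is a map that is locally a composition of such germs. Branches preserve every invariant set.

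Suppose $F$ is free, and let $Z$ be the union of the orbits that contain a cycle or a critical value of $o$. This set is countable. The orbit $T_x$ of a point $x\notin Z$ is a tree with valences $\kappa$. A curve $c:[0,1]\to X\setminus Z$ \emph{transports} $T_{c(0)}$: by lifting through $o$ and projecting by $t$ repeatedly, we attach to each vertex $v$ a curve $c_v$ in $X\setminus Z$ starting at $v$. The map $v\mapsto c_v(1)$ is an isomorphism onto $T_{c(1)}$.

\subsection{Polar Sets}

Let $\mathcal{S}$ be the space of continuous functions in $W^{1,2}(X)$, with the Sobolev norm $\|\cdot\|_{1,2}$. We use the following classical facts; see \cite{HKM,Ran95} and, for (P4), \cite{Fug57,Zie69}.
\begin{itemize}
\item[(P1)] Let $N$ be compact and polar. Then $C_c^\infty(X\setminus N)$ is dense in $W^{1,2}(X)$, and there are smooth functions $f\geq 1_N$ of arbitrarily small norm. By Evans' theorem, there is a smooth $V:X\setminus N\to[1,\infty)$ that tends to infinity at $N$ and has Laplacian bounded above.
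\item[(P2)] If $K$ is compact and non-polar in every component, then $\|f\|_{L^1}\leq C_K\|df\|_{L^2}$ for all $f\in\mathcal{S}$ vanishing on $K$.
\item[(P3)] If $f_n\in\mathcal{S}$ and $\sum\|f_n\|_{1,2}<\infty$, then $f_n\to 0$ outside a polar set.
\item[(P4)] The nonconstant curves that meet a given polar set form a family of modulus zero. So do the curves along which a given square integrable length element has infinite integral. The curves joining two disjoint non-polar compact subsets of a connected surface form a family of positive modulus.
\item[(P5)] If $X$ is connected and $N$ is compact and polar, every injective holomorphic or anti-holomorphic map $X\setminus N\to X$ extends across $N$.
\end{itemize}
For (P5), note that near $N$ the map omits a disk. Its composition with any meromorphic function whose poles lie in that disk is then bounded near $N$, and so extends.

\subsection{The Random Walk}

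Let $(x_n)$ be the Markov chain that stays put with probability $1/2$, and otherwise follows a uniformly chosen edge. Its operator is
$$Pf\coloneqq\frac12 f+\frac{1}{2\kappa}\,o_*(f\circ t).$$
It preserves $\mathcal{S}$, and it acts on locally constant functions by a primitive stochastic matrix. Fix a smooth conformal metric on $X$, with length element $\ell$ and area $m$, such that the areas of the components form the stationary probability vector of this matrix.

Consider the Hilbert space of real length elements $\alpha=\alpha(z)|dz|$, with $\|\alpha\|^2\coloneqq\int_X\kappa\,\alpha^2$, and the operator
$$L\alpha\coloneqq\frac12\alpha+\frac{1}{2\kappa}\sum_{o(e)=x}g_e^*\alpha .$$
For $f\in\mathcal{S}$, write $\|df\|$ for the norm of $|df|$, and note that $|dPf|\leq L|df|$.

\begin{lemma}\label{gap} If $F$ is non-elementary, then $\rho\coloneqq\|L\|<1$. In particular, $\|dPf\|\leq\rho\|df\|$.
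\end{lemma}

\begin{proof}
The operator $L$ is self-adjoint, and
$$\langle L\alpha,\alpha\rangle=\frac14\int_E(o^*\alpha+t^*\alpha)^2=\|\alpha\|^2-\frac14\int_E(o^*\alpha-t^*\alpha)^2 .$$
If $\|L\|=1$, there are unit vectors $\alpha_k$ with $o^*\alpha_k-t^*\alpha_k\to0$ in $L^2$. By Cauchy--Schwarz, the measures $\nu_k\coloneqq\alpha_k^2$ satisfy $o^*\nu_k-t^*\nu_k\to 0$ in total variation. A weak limit $\nu$ is nonzero and satisfies $o^*\nu=t^*\nu$, which is excluded.
\end{proof}

\begin{lemma}\label{rigid} Let $F$ be free, let $y,y'\notin Z$, and let $\tau:T_y\to T_{y'}$ be a graph isomorphism with $\tau(y)=y'$. If the walk started at $y$ satisfies $\mathbb{P}(\tau(x_n)=x_n)\to1$, then $y=y'$.
\end{lemma}

\begin{proof}
We claim that each component of $T_y\setminus\lbrace y\rbrace$ contains $x_n$ with probability bounded below for large $n$. If $\kappa\equiv2$, this holds by symmetry.

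Suppose $\kappa\not\equiv 2$. The map sending an edge $e$ with $\kappa(t(e))=2$ to the other edge at $t(e)$, oriented outwards, is holomorphic and injective, and it sends components of $E$ onto components. If it can be applied to $e$ as many times as $E$ has components, then the component of $e$ is periodic. The whole orbit of $o(e)$ then has valence $2$, which is impossible because it meets every component of $X$. So chains of vertices of valence $2$ have bounded length, and each component of $T_y\setminus\lbrace y\rbrace$ contains a bounded subdivision of the binary tree. It is therefore transient, and the walk enters it and stays there with positive probability.

By the claim, $\tau$ fixes vertices in two different components of $T_y\setminus\lbrace y\rbrace$. Hence $T_y=T_{y'}$, and $\tau$ fixes the geodesic between these vertices, which contains $y$.
\end{proof}

\section{Limit Set and Periodic Points}\label{limitset}

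In this section $F$ is non-elementary, and $C$ denotes a constant that may change from line to line.

\begin{proposition}\label{limit} There is a probability measure $\mu$, giving no mass to polar sets, with the following properties.
\begin{itemize}
\item[1.] For every starting point outside a polar set, the law of $x_n$ converges weakly to $\mu$.
\item[2.] $\Lambda\coloneqq\supp\mu$ is the smallest non-polar closed invariant set.
\item[3.] Either $\Lambda=X$ or $\Lambda$ is nowhere dense.
\end{itemize}
\end{proposition}

\begin{proof}
For $f\in\mathcal{S}$, let $\bar f$ be the locally constant function given by the means of $f$ on the components. The measure $f\mapsto m(Pf)$ has a density whose singularities are $O(|z|^{2/k-2})$ with $k\geq1$, so it lies in $L^q$ for some $q>1$. By the Sobolev inequality, $\|P(f-\bar f)\|_{L^1}\leq C\|df\|$. Hence
\begin{equation}\label{means}
|\overline{Pf}-P\bar f|\leq C\|df\|\quad\mbox{and}\quad|m(Pf)-m(f)|\leq C\|df\|.
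\end{equation}
Together with Lemma \ref{gap} and primitivity, this shows that $P^nf$ converges exponentially fast in $W^{1,2}$ to a constant $\mu(f)$, with $|\mu(f)|\leq C\|f\|_{1,2}$. The functional $\mu$ is positive, so it is a probability measure. By (P1) it gives no mass to polar sets. Part 1 follows from (P3), applied to a countable dense set of test functions.

Suppose $x\in\Lambda$ is adjacent to $y$. If $f\geq0$ and $f(y)>0$, then $Pf(x)>0$, so $\mu(f)=\mu(Pf)>0$. Thus $\Lambda$ is invariant. Now let $K$ be closed, invariant and non-polar. If $f\in\mathcal{S}$ vanishes on $K$, so does $P^nf$, and (P2) gives
\begin{equation}\label{decay}
\|P^nf\|_{L^1}\leq C_K\rho^n\|df\|.
\end{equation}
Taking $f=\dist(\cdot,K)$ we get $\mu(f)=0$, so $\Lambda\subset K$.

Finally, suppose that $\Lambda$ has interior and $\Lambda\neq X$. The interior and the complement of $\Lambda$ both meet every component of $X$. So the invariant set $\partial\Lambda$ separates each component and is non-polar, contradicting part 2.
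\end{proof}

\begin{proposition}\label{fixed} For every compact polar set $N$, some branch has an attracting fixed point in $\Lambda\setminus N$.
\end{proposition}

\begin{proof}
Enlarge $N$ to contain the critical values of $o$. We will kill the walk near $N$, at a cost smaller than the spectral gap.

Let $V$ be as in (P1). Since $|\nabla\log V|^2=\Delta V/V-\Delta\log V$, integration by parts and Cauchy--Schwarz give $\|f\,d\log V\|\leq C\|f\|_{1,2}$ for $f\in C_c^\infty(X\setminus N)$. Given $\eps>0$, put $\chi\coloneqq\min\lbrace1,(2-R^{-1}\log V)^+\rbrace$ with $R$ large. Then $\chi$ is Lipschitz, vanishes near $N$, and satisfies
$$m(\chi\neq1)\leq\eps^2\quad\mbox{and}\quad\|f\,d\chi\|\leq\eps\|f\|_{1,2}\ \mbox{ for all }f\in\mathcal{S}.$$
Put $f_0\coloneqq\chi$, $f_{n+1}\coloneqq\chi Pf_n$, $s_n\coloneqq m(f_n)$ and $b_n\coloneqq\|df_n\|$. As $f_n\geq0$, the Sobolev norms of $f_n$ and $Pf_n$ are at most $C(s_n+b_n)$. By Lemma \ref{gap} and (\ref{means}),
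$$b_{n+1}\leq\rho b_n+C\eps(s_n+b_n),\qquad s_{n+1}\geq s_n-Cb_n-C\eps(s_n+b_n),$$
with $C$ independent of $\eps$. For $\eps$ small, which we now fix, induction gives
\begin{equation}\label{cone}
b_n\leq\sqrt\eps\,s_n\quad\mbox{and}\quad s_{n+1}\geq\sqrt\rho\,s_n .
\end{equation}

Start the walk with law $m$, and put $w_n\coloneqq\chi(x_0)\cdots\chi(x_n)$, so that $\mathbb{E}w_n=s_n$. Let $G_{k,j}$ be the branch followed from time $k$ to time $j$. Then
$$\mathbb{E}\big(w_n|G_{0,n}'(x_0)|\big)\leq\int_X\ell\cdot L^n\ell\leq C\rho^n\leq C\rho^{n/2}s_n .$$
With $\varphi\coloneqq\dist(\cdot,\Lambda)$, estimates (\ref{decay}) and (\ref{cone}) give, for $k\leq n$,
$$\mathbb{E}\big(w_n\varphi(x_k)\big)\leq m\big(P^k(\varphi f_{n-k})\big)\leq C\rho^ks_{n-k}\leq C\rho^{k/2}s_n.$$
So for every $n$ there is a trajectory $x_0,\dots,x_n$ in $\supp\chi$ such that
$$\rho^{-n/2}|G_{0,n}'(x_0)|+\sum_{k\leq n}\varphi(x_k)\leq C.$$

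The steps of these trajectories belong to a compact family of conformal germs. By the Pliss lemma \cite{Pli72}, there is $\theta>0$ such that, for large $n$, at least $\theta n$ indices $k$ satisfy $|G_{k,j}'(x_k)|\leq\rho^{(j-k)/4}$ for all $j\in[k,n]$. Choose $r<\dist(\supp\chi,N)$ so small that every step extends to the disk of radius $r$ and its derivative varies there by a factor at most $\rho^{-1/8}$. For these indices $k$, induction on $j$ shows that $G_{k,j}$ extends to $D(x_k,r)$ with derivative at most $\rho^{(j-k)/8}$.

All but boundedly many of these indices satisfy $\varphi(x_k)<r$. For $n$ large we can pick two of them, $k<j$, with $\dist(x_k,x_j)<r/4$ and $\rho^{(j-k)/8}<1/4$. Then $G_{k,j}$ contracts $D(x_k,r)$ into $D(x_k,r/2)$. Its fixed point lies outside $N$. It attracts a point of $\Lambda$, so it belongs to $\Lambda$.
\end{proof}

\begin{remark}\label{spread} Let $F$ be free, and let $O$ be an open set meeting $\Lambda$. The points of $\Lambda$ that no branch sends into $O$ form a compact polar set. Indeed, each of them lies in $Z$ or has an orbit missing $O$. The points of $\Lambda$ whose orbit misses $O$ form a proper closed invariant subset of $\Lambda$, which is polar by Proposition \ref{limit}.
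\end{remark}

\section{Branches Close to the Identity}\label{near}

We write $[f,g]\coloneqq fgf^{-1}g^{-1}$. The following proposition is the main step of the paper.

\begin{proposition}\label{commutators} Let $F$ be free, and let $\nu$ be a finite non-atomic measure with $|\pi_1^*\nu\wedge\pi_2^*\nu|>|\nu|$. Then on some disk $D$ centered in $\supp\nu$ there are branches $\phi_k\neq\id$ such that $\phi_{k+2}=[\phi_k,\phi_{k+1}]$ and $\phi_k\to\id$ uniformly.
\end{proposition}

\begin{proof}
\emph{Step 1: a free group of words.} Put $\eta\coloneqq\pi_1^*\nu\wedge\pi_2^*\nu$. This measure has no atoms. So we can choose disjoint compact sets $\Gamma_1,\dots,\Gamma_q\subset\Gamma$ with $\sum\eta(\Gamma_i)>|\nu|$, having disjoint open neighborhoods $V_i$ on which $\pi_1$ and $\pi_2$ are injective. Put $\gamma_i\coloneqq\pi_2\circ(\pi_1|_{V_i})^{-1}$.

A reduced word $w$ in the free group on $q$ letters defines an injective branch $\gamma_w$, on the open set where the corresponding composition of the $\gamma_i^{\pm1}$ makes sense. The map $\gamma_v\circ\gamma_w$ is a restriction of $\gamma_{vw}$. Since the $V_i$ are disjoint, a reduced word follows a non-backtracking path. Hence, if $w\neq1$, the fixed points of $\gamma_w$ lie in $Z$, and $\gamma_w$ is not the identity on any open set.

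\emph{Step 2: a measure-preserving graph.} Let $h_j\coloneqq d\eta/d\pi_j^*\nu$, which takes values in $(0,1]$ $\eta$-almost everywhere. Consider the graph with vertex space $(X\times[0,1],\nu\otimes ds)$ and edge space $(\bigcup\Gamma_i\times[0,1],\eta\otimes ds)$, in which $(\zeta,s)$ joins
$$(\pi_1(\zeta),h_1(\zeta)s)\quad\mbox{to}\quad(\pi_2(\zeta),h_2(\zeta)s).$$
We discard the null set lying over $Z$. On each $\Gamma_i\times[0,1]$, both endpoint maps are injective and preserve measure. The edges have larger total measure than the vertices.

Delete the vertices of degree at most $1$ together with their edges, and repeat this countably many times. Each round removes at least as much vertex measure as edge measure. Then delete the components in which every degree is $2$, which carry equal vertex and edge measure. What remains has positive measure and all degrees at least $2$, and each of its components contains a vertex of degree at least $3$.

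\emph{Step 3: positive entropy and zero exponent.} The non-backtracking random walk $(\epsilon_n)$ on the oriented edges of this graph preserves the edge measure. Let $\Phi$ be a bounded function of an oriented edge. By the ergodic theorem for stationary Markov chains, $\frac1n\sum_{k\leq n}\Phi(\epsilon_k)$ converges almost surely to a function $\Phi^*(\epsilon_1)$, and $\Phi^*(\epsilon_2)=\Phi^*(\epsilon_1)$ almost surely.

At a vertex of degree at least $3$, this identity forces $\Phi^*$ to take a single value on all incoming and outgoing edges. The same then holds at the neighboring vertices, and so on. Thus $\Phi^*$ is constant on almost every component, \emph{both orientations included}. Moreover $\Phi$ and $\Phi^*$ have the same integral over every measurable union of components.

Take for $\Phi$ the logarithm of the norm of the derivative of the map $\gamma_i^{\pm1}$ attached to the edge. It changes sign under reversal, so $\Phi^*=0$. Take instead $\Phi=\log(\deg-1)$, evaluated at the terminal vertex. It is nonnegative, and positive somewhere in each component, so $\Phi^*>0$ almost everywhere. The Birkhoff sums of this second function give minus the logarithm of the probability of the path followed.

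Fix a typical initial edge, with origin over a point $x\in\supp\nu$. We conclude that there is $h>0$ with the following property. For every $\delta>0$ and all large $n$, there are at least $e^{hn}$ reduced words $w$ of length $n$ such that $\gamma_w$ is defined at $x$, and all its partial compositions have derivative at $x$ of norm between $e^{-\delta n}$ and $e^{\delta n}$.

\emph{Step 4: the pigeonhole principle.} Take $\delta\coloneqq h/20$ and $r\coloneqq e^{-3\delta n}$. The paths above use only edges in the compact sets $\Gamma_i$. By induction on the number of letters, each such $\gamma_w$ is defined on $D(x,e^{-2\delta n})$. Indeed, the successive images have diameter $O(e^{-\delta n})$, so the total distortion is $O(ne^{-\delta n})$. The last image lies in one chart of a fixed finite atlas. By the Koebe theorem, in these charts
$$\gamma_w(z)=\gamma_w(x)+\gamma_w'(x)(z-x)(1+o(1))\quad\mbox{for }|z-x|\leq 2r,$$
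uniformly in $w$ as $n\to\infty$.

Sort the words by their chart, by $\gamma_w(x)$ up to $e^{-5\delta n}$, and by $\log\gamma_w'(x)\in\mathbb{C}/2\pi i\mathbb{Z}$ up to $1/n$. There are $O(n^3e^{10\delta n})$ classes, so some class $\mathcal{A}$ has more than $4n+1$ words. Fix $w_0\in\mathcal{A}$. Since $r|\gamma_w'(x)|\gg e^{-5\delta n}$, each map $\gamma_{w_0}^{-1}\circ\gamma_w$ with $w\in\mathcal{A}$ is defined on $|z-x|<r$ and is within $o(r)$ of the identity there.

A cyclic subgroup of a free group has at most $4n+1$ elements of length at most $2n$. So two of the words $w_0^{-1}w$ do not commute. Call them $v_1$ and $v_2$, and put $v_{k+2}\coloneqq[v_k,v_{k+1}]$. Non-commuting elements of a free group generate a free group of rank two. By induction, $v_k$ and $v_{k+1}$ never commute, and so $v_k\neq1$ for all $k$.

\emph{Step 5: convergence.} Rescale $|z-x|<r$ to the unit disk. Suppose $f$ and $g$ are injective on $|z|<R$, and are within $\eps_f,\eps_g\leq\tau/8$ of the identity. By Rouch\'e's theorem, $[f,g]$ is defined on $|z|<R-\tau$. With $y=f^{-1}g^{-1}(z)$ we have $[f,g](z)-z=f(g(y))-g(f(y))$. The Cauchy estimates for $f-\id$ and $g-\id$ on $|z|<R-\tau/2$ then give
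$$|[f,g](z)-z|\leq4\eps_f\eps_g/\tau .$$
Put $\phi_k\coloneqq\gamma_{v_k}$. We claim that $\phi_k$ is defined on $|z|<\frac12+2^{-k}$ and is within $2^{-k-5}$ of the identity there. For $k=1,2$ this holds if $n$ is large. The inductive step from $k,k+1$ to $k+2$ is the estimate above with $\tau=2^{-k-2}$. We take for $D$ the disk $|z|<\frac12$.
\end{proof}

\section{Real Correspondences}\label{real}

In this section $F$ is free and non-elementary. Let $\Lreg$ be the set of points of $\Lambda$ near which $\Lambda$ is a smooth real-analytic curve.

\subsection{Analytic Arcs}

\begin{proposition}\label{arc} Suppose $\Lambda\neq X$, and that there are branches $\phi_k$ as in Proposition \ref{commutators} on a disk $D$ meeting $\Lambda$. Then $\Lreg\neq\emptyset$.
\end{proposition}

\begin{proof}
By Proposition \ref{fixed} and Remark \ref{spread}, some branch $g$ has an attracting fixed point in $\Lambda\cap D$. Choose a coordinate near that point in which $g(z)=\lambda z$, with $0<|\lambda|<1$.

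Suppose that branches $\theta_j$ and positive numbers $t_j\to0$ satisfy $(\theta_j-\id)/t_j\to Y$ uniformly near $0$. Then the iterates $\theta_j^{\pm\lfloor s/t_j\rfloor}$ converge to the flow of $Y$ at time $\pm s$, for small $s>0$. So this flow preserves $\Lambda$. We construct such a vector field in two cases.
\begin{itemize}
\item Suppose $c_k\coloneqq\phi_k(0)\neq0$ for infinitely many $k$. We have $\phi_k(z)=z+c_k+O(\eps_k|z|)$, with $|c_k|\leq\eps_k\to0$. Choose $n_k\geq0$ so that $t_k\coloneqq|\lambda^{-n_k}c_k|$ lies between $|\lambda|\sqrt{\eps_k}$ and $\sqrt{\eps_k}$. Then $g^{-n_k}\phi_kg^{n_k}(z)=z+\lambda^{-n_k}c_k+O(\eps_k)$, and a subsequence gives a nonzero constant field $Y$.
\item Otherwise $\phi_k$ fixes $0$ for all large $k$. Being a nontrivial commutator, some $\phi_k$ has the form $z+cz^{p+1}+\cdots$, with $c\neq0$ and $p\geq1$. A subsequence of the branches $g^{-n}\phi_kg^n$, with $t_n=|\lambda|^{pn}$, gives $Y=c'z^{p+1}$ with $c'\neq0$.
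\end{itemize}

Since $\mu$ has no atoms, $\Lambda$ has no isolated points. So in both cases $Y$ is nonzero at some point of $\Lambda\cap D$. In a holomorphic flow box at that point, $\Lambda$ is a product $I\times S$ of a horizontal interval and a closed set $S$. By Proposition \ref{limit}, $S$ has empty interior. If $S$ has an isolated point, we are done.

Suppose it has none. On a smaller box, and for large $k$, the map $\phi_k$ sends each horizontal segment of $\Lambda$ into a horizontal segment. Hence $\operatorname{Im}\phi_k'$ vanishes on infinitely many segments accumulating inside the box, and so vanishes identically. Thus $\phi_k$ is affine for all large $k$. Then $\phi_{k+2}$ and $\phi_{k+3}$ are translations and $\phi_{k+4}=\id$, a contradiction.
\end{proof}

\subsection{The Global Reflection}

\begin{proposition}\label{reflection} If $\Lreg\neq\emptyset$, then $F$ is real.
\end{proposition}

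\begin{proof}
By Remark \ref{spread}, $\Lambda\setminus\Lreg$ is polar. So $\mu(\Lreg)=1$, and $\Lreg$ is dense in $\Lambda$ and meets every component of $X$. The Schwarz reflections in $\Lreg$ glue to an injective anti-holomorphic map $\sigma_0$ on an open neighborhood $U$ of $\Lreg$. Germs of branches at points of $\Lreg$ commute with $\sigma_0$.

Let $Z'$ be the union of $Z$, the orbits meeting $\sigma_0^{-1}(Z)$, and the exceptional set in part 1 of Proposition \ref{limit}. It is polar. The length element $\alpha\coloneqq\sum_nL^n\ell$ is square integrable by Lemma \ref{gap}. Call a nonconstant rectifiable curve $c:[0,1]\to X\setminus Z'$ \emph{admissible} if $c(0)\in\Lreg$ and $\int_c\alpha<\infty$.

\emph{Step 1: continuation.} Let $c$ be admissible, and transport $T\coloneqq T_{c(0)}\subset\Lreg$ along it. Call $v\in T$ \emph{good} if $c_v$ is contained in $U$. For the walk started at $c(0)$, the law of $x_n$ tends to $\mu$, and
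$$\mathbb{E}\operatorname{length}(c_{x_n})=\int_cL^n\ell\to0 .$$
Hence $x_n$ is good with probability tending to $1$.

If $v$ is good, then $\sigma_0\circ c_v$ is a curve in $X\setminus Z$ starting at $v$, so it also transports $T$. Let $c_w^*$ be the curve that it attaches to $w\in T$. Locally in time, $c_w^*=g_2\circ\sigma_0\circ g_1\circ c_w$, where the branches $g_1$ and $g_2$ vary by analytic continuation. At time $0$ we have $g_2=g_1^{-1}$, so the composition equals $\sigma_0$. Therefore $\sigma_0$ continues along $c_w$ as an anti-holomorphic local diffeomorphism, and the continuation sends $c_w$ to $c_w^*$. In particular, $c_w^*$ does not depend on the good vertex $v$.

Put $y\coloneqq c(1)$, let $s_c$ be the germ at $y$ obtained by continuing $\sigma_0$ along $c$, and put $y^*\coloneqq s_c(y)$. The map $c_w(1)\mapsto c_w^*(1)$ is an isomorphism $\iota_c:T_y\to T_{y^*}$. For the walk started at $y$,
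\begin{equation}\label{agree}
\mathbb{P}\big(x_n\in U\mbox{ and }\iota_c(x_n)=\sigma_0(x_n)\big)\to1 .
\end{equation}

\emph{Step 2: absence of monodromy.} Let $c_1,c_2$ be admissible, with endpoints $y_1,y_2$. Isomorphisms of trees carry the walk to the walk. If $y_1=y_2$, then by (\ref{agree}) Lemma \ref{rigid} applies to $\iota_{c_2}\circ\iota_{c_1}^{-1}$, and gives $y_1^*=y_2^*$. If $y_1^*=y_2^*$, then by (\ref{agree}) and the injectivity of $\sigma_0$ it applies to $\iota_{c_2}^{-1}\circ\iota_{c_1}$, and gives $y_1=y_2$. So $y\mapsto y^*$ is a well defined injection on the set of endpoints of admissible curves.

\emph{Step 3: extension.} Given an admissible $c$, choose a small coordinate square centered at $c(1)$ on which $s_c$ is a diffeomorphism. By (P4), almost every horizontal or vertical chord of the square misses $Z'$ and has finite $\alpha$-length. One such chord meets a terminal subarc of $c$, and it crosses all the perpendicular chords. So almost every point $y$ of the square is the endpoint of an admissible curve with terminal germ $s_c$, and thus $y^*=s_c(y)$.

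It follows that the maps $s_c$ glue to an anti-holomorphic local diffeomorphism $\sigma$ on an open set $O$ containing all admissible endpoints. It is injective on a subset of full measure, hence injective. No admissible curve ends in the compact set $X\setminus O$, so this set is polar by (P4). Each component of $X$ is mapped into itself, and by (P5) $\sigma$ extends to $X$. Using short admissible curves, we see that $\sigma=\sigma_0$ near $\Lreg$. So $\sigma$ is an involution fixing $\Lambda$.

Each component of $\Gamma$ contains an edge over $\Lreg\setminus Z$, whose germ commutes with $\sigma$. Therefore $\sigma\times\sigma$ preserves the curve $(\pi_1,\pi_2)(\Gamma)$. Trees have no multiple edges, so $\Gamma$ is the normalization of this curve, and $\sigma\times\sigma$ lifts to the required $\tilde\sigma$.
\end{proof}

\section{Classification of Free Correspondences}\label{classification}

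We identify a function $u$ on $\Gamma$ with the function on $E$ given by $u(\zeta,+)=u(\zeta)$ and $u(\zeta,-)=1-u(\zeta)$. Condition (\ref{klein}) then becomes
\begin{equation}\label{weights}
0\leq u\leq1,\qquad u(e)+u(\bar e)=1,\qquad o_*u\leq1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}]
By Propositions \ref{commutators}, \ref{arc} and \ref{reflection}, inequality (\ref{ineq}) holds for every finite non-atomic measure carried by $\Lambda$.

For a bounded Borel function on $\Lambda$ or on $o^{-1}(\Lambda)$, denote by $H$ its harmonic extension to $\Omega$ or to $o^{-1}(\Omega)$, given by Brownian motion. The lifts under $o$ of a Brownian path are Brownian paths up to a change of time. Hence $o_*H=Ho_*$. Also, $H$ commutes with reversal.

Choose a point in each component of $\Omega$, and let $\omega$ be a convex combination, with positive coefficients, of the harmonic measures of these points. It has no atoms. A Borel set $S\subset o^{-1}(\Lambda)$ is $o^*\omega$-null if and only if $Ho_*1_S=0$, that is, if and only if $H1_S=0$. So reversal preserves the class of $o^*\omega$, and $H$ is well defined on $L^\infty(o^*\omega)$.

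Let $\mathcal{U}\subset L^\infty(o^*\omega)$ be the set of functions satisfying the first two conditions in (\ref{weights}). Then $o_*\mathcal{U}$ is convex and weak-$*$ compact in $L^\infty(\omega)$. Suppose it is disjoint from the weak-$*$ closed convex set $\lbrace f\leq1\rbrace$. By the Hahn--Banach theorem, there is $\varphi\in L^1(\omega)$ such that
$$\sup_{f\leq1}\int f\varphi\,d\omega<\min_{u\in\mathcal{U}}\int(o_*u)\varphi\,d\omega .$$
The left side is finite, so $\varphi\geq0$. With $\nu\coloneqq\varphi\,\omega$, the inequality reads
$$|\nu|<\min_{0\leq u\leq1}\left(\int_\Gamma u\,d\pi_1^*\nu+\int_\Gamma(1-u)\,d\pi_2^*\nu\right)=|\pi_1^*\nu\wedge\pi_2^*\nu|,$$
a contradiction. So (\ref{weights}) has a solution almost everywhere over $\Lambda$. Its harmonic extension solves (\ref{weights}) over $\Omega$, which proves part 1.

If $\nu$ is carried by $\Omega$, then $|\pi_1^*\nu\wedge\pi_2^*\nu|\leq\int o_*u\,d\nu\leq|\nu|$. Both sides of (\ref{ineq}) are additive over the invariant partition $X=\Lambda\sqcup\Omega$, so part 2 follows.
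\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose $\Lambda=X$. The points whose orbit misses a given nonempty open set form a proper closed invariant set, which is polar. Using a countable base, we obtain part 1.

Now suppose that $\Lambda\neq X$ and $F$ is not real. Then $\Lambda$ is nowhere dense. Let $u$ be given by Theorem \ref{B}, and let $W$ be a block. Since $o$ and $t$ are proper over $\Omega$, the set $W$ is a union of components of $\Omega$, and each of its orbits meets all of them. By the maximum principle, on each component of $o^{-1}(W)$ we have $u\equiv0$, $u\equiv1$ or $0<u<1$. Likewise, on each component of $W$, either $o_*u\equiv1$ or $o_*u<1$. We distinguish three cases.

\emph{Case 1: on some component $W'$ of $W$, either $o_*u<1$, or at least three edges leaving each vertex have $u>0$.} Put $p(s)\coloneqq3s^2-2s^3$ and
$$\beta\coloneqq1-o_*(p\circ u).$$
At a vertex $x$, make three independent draws, each giving the edge $e$ with probability $u(e)$, and no edge with probability $1-o_*u(x)$. Then $\beta(x)$ is the probability that no edge is drawn more than once. So $\beta$ is continuous and nonnegative, and it is positive on $W'$.

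Since $p(s)+p(1-s)=1$, the two orientations of an edge together contribute $1$ to the sum of $p\circ u$. A subtree with $k$ vertices has $k-1$ edges, so the sum of $\beta$ over its vertices is at most $1$. Hence
$$\sum_{y\in T_x}\beta(y)\leq1\quad\mbox{for all }x\in W\setminus Z .$$
Thus each compact subset of $W'$ meets the orbits outside $Z$ in a bounded number of points. The same holds for each compact subset of $W$, because its points are within a bounded number of steps of a compact subset of $W'$. Finally, $o$ and $t$ are open. So if an orbit in $Z$ has $k$ points in an open set, nearby orbits outside $Z$ have at least $k$ points there. Therefore $W$ is of Kleinian type.

In the remaining cases, $o_*u\equiv1$ on $W$, and at most two edges leaving each vertex have $u>0$.

\emph{Case 2: $u$ takes only the values $0$ and $1$ over $W$.} Then $o:\lbrace u=1\rbrace\to W$ has degree one, and $f\coloneqq t\circ o^{-1}$ is a proper holomorphic self-map of $W$. Every edge has exactly one orientation with $u=1$. So the edges are the pairs $\lbrace x,f(x)\rbrace$, and $W$ is of Fatou type.

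\emph{Case 3: $E_0\coloneqq\lbrace e\in o^{-1}(W)\,|\,0<u(e)<1\rbrace$ is nonempty.} This set is invariant under reversal, and $o:E_0\to W_0\coloneqq o(E_0)$ is proper of degree two. Let $j$ be its deck involution. An edge $e\notin E_0$ with origin in $W_0$ has $u(e)=0$. Whenever $u(e)=0$ we have $u(\bar e)=1$, so $t(e)\notin W_0$ and all other edges leaving $t(e)$ have $u=0$. Hence a non-backtracking path between two points of $W_0$ uses only edges of $E_0$. The preimages in $E_0$ of the orbits of $F$ are therefore the orbits of the group generated by $j$ and the reversal, and $W$ is of dihedral type.
\end{proof}

\section{Rational Functions and the Family $\lbrace\F\rbrace_a$}\label{families}

It remains to check the hypotheses of Theorem \ref{A} in the two families.

\begin{lemma}\label{generic} Consider an irreducible algebraic family of pairs of rational functions of fixed degrees. Suppose that, for a nonempty open set of parameters, uncountably many orbits are trees. Then the very general member is free.
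\end{lemma}

\begin{proof}
Let $\Sigma_n$ be the set of parameters for which infinitely many vertices lie on a cycle of length $n$. It is constructible, and every member that is not free belongs to some $\Sigma_n$. For a parameter in $\Sigma_n$, those vertices form an infinite constructible set, so they fill a component of $X$ up to finitely many points. Then only finitely many orbits are trees. Hence $\Sigma_n$ misses a nonempty open set, and it is not Zariski dense.
\end{proof}

\begin{remark}\label{root} Suppose the edges of a connected graph are oriented so that every vertex has at most one outgoing edge, and some vertex has none. Then the graph is a tree. Indeed, a cycle would be oriented cyclically and all other edges would point towards it, so every vertex would have an outgoing edge.
\end{remark}

\begin{proof}[Proof of Theorem \ref{C}]
The measures $A^*\nu$ and $B^*\nu$ have masses $k|\nu|$ and $l|\nu|$, so the correspondence is non-elementary.

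Consider the pairs for which $A$ is injective near $\lbrace|z|\leq1\rbrace$, $B$ is injective near $\lbrace|z|\geq1\rbrace$, and the images of these two closed disks are disjoint. They form an open set. It is nonempty, as one sees by composing any two rational functions with suitable M\"obius maps. For such a pair, orient the edge $z$ away from $A(z)$ if $|z|\leq1$, and away from $B(z)$ otherwise. By Remark \ref{root}, the orbit of any point outside the two images is a tree. So the very general pair is free, by Lemma \ref{generic}.

Since $\Lambda\subset K\neq\Ch$, Theorems \ref{A} and \ref{B} give the second alternative unless the pair is real. In the real case, $\sigma$ and $\tilde\sigma$ have fixed points, so both are M\"obius conjugate to $z\mapsto\bar z$.
\end{proof}

\begin{remark} The proof of freeness also works when $k=l$, and for equation (\ref{two}) when $k,l\geq2$. In those cases Theorems \ref{A} and \ref{B} apply to every very general pair that is non-elementary.
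\end{remark}

\begin{proof}[Proof of Theorem \ref{D}]
We first check freeness. For $|a-4|<3$, there are open sets $\Delta_Q$ and $\Delta_J$ with union $\Ch\setminus\lbrace1\rbrace$, on which $Q$ and $R_a$ respectively are injective \cite[Section 3]{BulLom20}. Orient the edge $z\neq1$ away from $Q(z)$ if $z\in\Delta_Q$, and away from $R_a(z)$ otherwise. For $z$ in the nonempty open set $\Delta_Q\cap\Delta_J$, the vertex $R_a(z)$ has no outgoing edge. Only one orbit contains the edge $1$. By Remark \ref{root} and Lemma \ref{generic}, the pair is free for all but countably many $a$.

Next, suppose that $\eta=Q^*\nu_1=R_a^*\nu_2$ is a nonzero finite measure. Near $z=1$, it is invariant under $J_a$ and under the local deck involution of $Q$. The latter is not a M\"obius map, so their composition is a nontrivial germ tangent to the identity. Every point of a punctured neighborhood of $1$ is wandering for this germ or for its inverse. Hence $\eta$ vanishes on that punctured neighborhood, and $\psi(z)\coloneqq1/(z-1)$ is $\eta$-integrable on $\Ch\setminus\lbrace1\rbrace$.

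Since $Q'(1)=0$, the sum of $\psi$ over every fiber of $Q$ vanishes, except for the fiber $Q^{-1}(-2)=\lbrace1,1,-2\rbrace$. Also $\psi+\psi\circ J_a=2/(a-1)$. With $b\coloneqq\nu_1(\lbrace-2\rbrace)\leq|\eta|/3$, we get
$$-\frac b3=\int_{z\neq1}\psi\,d\eta=\frac{|\eta|-2b}{a-1}.$$
So $a$ is real. Thus the pair is non-elementary for every $a\notin\mathbb{R}$.

If the pair is real, then $\tilde\sigma$ preserves the critical points of $Q$ and those of $R_a$, with their multiplicities. It fixes $\infty$ and preserves $\lbrace\pm1\rbrace$, so $\tilde\sigma(z)=\pm\bar z$. It also preserves $\lbrace1,a\rbrace$, so $a$ is real. Theorem \ref{A} now gives the first statement.

Finally, put $s\coloneqq\sqrt{|a|}$. As $a\to\infty$,
$$s^{-3}Q(sz)\to z^3\quad\mbox{and}\quad a^2s^{-2}R_a(sz)\to z^2,$$
locally uniformly in $\mathbb{C}$. Let $\eta$ be normalized area on the annulus $1<|z|<2$. It is the pull-back under $z^3$ of a measure $\nu_1$ of mass $1/3$, and under $z^2$ of a measure $\nu_2$ of mass $1/2$. In the rescaled coordinates, let $\nu$ be equal to $\nu_1$ on the first sphere and to $\nu_2$ on the second. On the annulus, both $\pi_1^*\nu$ and $\pi_2^*\nu$ converge to $\eta$ in total variation. Since $|\eta|=1>5/6=|\nu|$, inequality (\ref{ineq}) fails for large $|a|$. By Theorem \ref{B}, we conclude that $\Lambda=X$.
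\end{proof}

\begin{thebibliography}{99}

\bibitem{AHL} N. Alon, S. Hoory and N. Linial. The Moore bound for irregular graphs. \emph{Graphs Combin.}, 18:53--57, 2002.

\bibitem{Bel} J. Bella\"iche. On self-correspondences on curves. arXiv:2004.09689.

\bibitem{Bul00} S. Bullett. A combination theorem for covering correspondences and an application to mating polynomial maps with Kleinian groups. \emph{Conform. Geom. Dyn.}, 4:75--96, 2000.

\bibitem{BulCur12} S. Bullett and A. Curtis. A holomorphic correspondence at the boundary of the Klein combination locus. \emph{Ann. Fac. Sci. Toulouse Math.}, 21:1119--1137, 2012.

\bibitem{BulLom20} S. Bullett and L. Lomonaco. Mating quadratic maps with the modular group II. \emph{Invent. Math.}, 220:185--210, 2020.

\bibitem{Tess} S. Bullett, L. Lomonaco, A. Lobato do Nascimento, P. I. Suarez Navarro and M. Ratis Laude. Tessellating the discreteness locus for the modular mating family of correspondences. arXiv:2608.17243.

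\bibitem{BulPen94} S. Bullett and C. Penrose. Mating quadratic maps with the modular group. \emph{Invent. Math.}, 115:483--511, 1994.

\bibitem{BulPen01} S. Bullett and C. Penrose. Regular and limit sets for holomorphic correspondences. \emph{Fund. Math.}, 167:111--171, 2001.

\bibitem{CarGhy85} Y. Carri\`ere and \'E. Ghys. Relations d'\'equivalence moyennables sur les groupes de Lie. \emph{C. R. Acad. Sci. Paris S\'er. I}, 300:677--680, 1985.

\bibitem{CulSha92} M. Culler and P. Shalen. Paradoxical decompositions, 2-generator Kleinian groups, and volumes of hyperbolic 3-manifolds. \emph{J. Amer. Math. Soc.}, 5:231--288, 1992.

\bibitem{Der13} B. Deroin. The Poisson boundary of a locally discrete group of diffeomorphisms of the circle. \emph{Ergodic Theory Dynam. Systems}, 33:400--415, 2013.

\bibitem{Din02} T.-C. Dinh. Ensembles d'unicit\'e pour les polyn\^omes. \emph{Ergodic Theory Dynam. Systems}, 22:171--186, 2002.

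\bibitem{Din05} T.-C. Dinh. Distribution des pr\'eimages et des points p\'eriodiques d'une correspondance polynomiale. \emph{Bull. Soc. Math. France}, 133:363--394, 2005.

\bibitem{DKW} T.-C. Dinh, L. Kaufmann and H. Wu. Dynamics of holomorphic correspondences on Riemann surfaces. \emph{Internat. J. Math.}, 31:2050036, 2020.

\bibitem{EreStr11} A. Eremenko and S. van Strien. Rational maps with real multipliers. \emph{Trans. Amer. Math. Soc.}, 363:6453--6463, 2011.

\bibitem{Fug57} B. Fuglede. Extremal length and functional completion. \emph{Acta Math.}, 98:171--219, 1957.

\bibitem{Gab00} D. Gaboriau. Co\^ut des relations d'\'equivalence et des groupes. \emph{Invent. Math.}, 139:41--98, 2000.

\bibitem{Ghy93} \'E. Ghys. Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e. \emph{Bol. Soc. Brasil. Mat.}, 24:137--178, 1993.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio. \emph{Nonlinear potential theory of degenerate elliptic equations}. Oxford University Press, 1993.

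\bibitem{KLZ} L. Kaufmann, M. Luo and Q. Zhou. Equidistribution of periodic points for balanced correspondences. arXiv:2612.37170.

\bibitem{Lev90} G. Levin. Symmetries on a Julia set. \emph{Math. Notes}, 48:1126--1131, 1990.

\bibitem{LorReb03} F. Loray and J. Rebelo. Minimal, rigid foliations by curves on $\mathbb{CP}^n$. \emph{J. Eur. Math. Soc.}, 5:147--201, 2003.

\bibitem{Nak94} I. Nakai. Separatrices for non solvable dynamics on $\mathbb{C},0$. \emph{Ann. Inst. Fourier}, 44:569--599, 1994.

\bibitem{Pak08} F. Pakovich. On polynomials sharing preimages of compact sets, and related questions. \emph{Geom. Funct. Anal.}, 18:163--183, 2008.

\bibitem{Pak25a} F. Pakovich. Rational functions sharing preimages and height functions. arXiv:2503.14413.

\bibitem{Pak25b} F. Pakovich. Holomorphic maps sharing preimages over finitely generated fields. arXiv:2511.08506.

\bibitem{Pli72} V. A. Pliss. On a conjecture of Smale. \emph{Differ. Uravn.}, 8:268--282, 1972.

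\bibitem{Ran95} T. Ransford. \emph{Potential theory in the complex plane}. Cambridge University Press, 1995.

\bibitem{Zie69} W. P. Ziemer. Extremal length and $p$-capacity. \emph{Michigan Math. J.}, 16:43--51, 1969.

\end{thebibliography}
\end{document}
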